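\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\parskip=\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\operatornamewithlimits{\mathbb{E}}}
\newcommand{\eps}{\epsilon}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\rel}[1]{\mathsf{#1}}

\begin{document}
\title{Polynomial Testability of Linear-Invariant Properties\\ Is $\Sigma^0_2$-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A property of Boolean functions on $\F_2^n$ given by finitely many forbidden linear patterns can always be tested with a number of queries that depends only on the distance $\eps$. We ask when this number is polynomial in $1/\eps$, and show that the question is $\Sigma^0_2$-complete. In particular it is undecidable, and neither answer can always be certified by a finite witness.

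This follows from a realization theorem. Given a Turing machine that rings a bell $N(t)$ times up to time $t$, we construct a finite family of patterns whose query complexity lies between $\eps^{-N(\eps^{-1/40})/7}$ and $\eps^{-C N(\eps^{-C})}$. The lower bound holds for adaptive testers with two-sided error, and the upper bound is a removal lemma. We obtain finite families with tight superpolynomial complexities, such as $\eps^{-\Theta(\log(1/\eps))}$ and $\eps^{-\Theta(\log^*(1/\eps))}$, and polynomially testable families whose exponents have no computable bound.
\end{abstract}

\section{Introduction}

Let $\mathcal P$ be a property of functions $f:\F_2^n\to\{0,1\}$. The distance between two functions is the fraction of points on which they differ, and $f$ is \emph{$\eps$-far} from $\mathcal P$ if its distance from every member is at least $\eps$. A \emph{tester} makes queries to $f$. It must accept members of $\mathcal P$, and reject $\eps$-far functions, each with probability at least $2/3$. The \emph{query complexity} $q(\eps)$ is the least number of queries that suffices for every $n$. Testers may be adaptive and may err on both sides. We call $\mathcal P$ \emph{polynomially testable} if $q(\eps)\le\eps^{-C}$ for some $C$ and all $\eps\le 1/2$.

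The linearity test of Blum, Luby and Rubinfeld \cite{BLR} is the prototype. Kaufman and Sudan \cite{KS} traced its success to invariance under linear maps of the domain, for properties that form a vector space. Following Green's test for triangle-freeness \cite{Green}, Bhattacharyya, Chen, Sudan and Xie \cite{BCSX} began the systematic study of invariant properties that are not vector spaces. They tested freeness from a graphic matroid, with a tower-type bound, and asked whether such weak bounds are ever needed. They also proposed finite conjunctions of forbidden patterns as the general class to study.

The qualitative side of this program is complete. After the work of \cite{KSV,Shapira,BGS,BFHHL}, Tidor and Zhao \cite{TZ} proved that every such conjunction is testable. The quantitative side was posed by Bhattacharyya, Grigorescu, Raghavendra and Shapira \cite{BGRS}: characterize the linear-invariant properties that are polynomially testable. We show that this problem has no effective solution, even for finite conjunctions, and we determine exactly how unsolvable it is.

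\paragraph{The properties, and our results:}

\begin{defn}
A \emph{family of patterns} is a set $\calf$ of functions $\F_2^d\to\{0,1\}$, for some $d$. A function $f:\F_2^n\to\{0,1\}$ is \emph{$\calf$-free} if $f\circ L\notin\calf$ for every linear map $L:\F_2^d\to\F_2^n$. The \emph{$\calf$-density} of $f$ is the probability that $f\circ L\in\calf$ for a uniformly random $L$. We write $q_\calf$ for the query complexity of $\calf$-freeness.
\end{defn}

These properties are exactly the finite conjunctions of the $(\mathcal M,\Sigma)$-freeness properties of \cite{BCSX}. Recall that a set is $\Sigma^0_2$ if it is defined by a formula $\exists a\,\forall b\,R$ with $R$ decidable. A $\Sigma^0_2$-complete set is strictly harder than the halting problem.

\begin{theorem}\label{thm:complete}
The set of families $\calf$ for which $\calf$-freeness is polynomially testable is $\Sigma^0_2$-complete. In particular, neither this set nor its complement is recursively enumerable.
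\end{theorem}

We prove this by showing that query complexity can be programmed. A \emph{clock} is a deterministic Turing machine that runs forever on one tape with cells $0,1,2,\dots$. It starts on a blank tape with its head on cell $0$. Some of its states, including the initial one, are called ringing. The clock \emph{rings} whenever its head is on cell $0$ in a ringing state. Let $N(t)\ge1$ be the number of times in $[0,t]$ at which it rings.

\begin{theorem}\label{thm:main}
From any clock one can compute a family $\calf$ with the following properties.
\begin{enumerate}
\item There is a constant $C$ such that, for all $\eps\le1/2$, every function that is $\eps$-far from $\calf$-free has $\calf$-density at least $\eps^{C N(\eps^{-C})}$. Hence there is a non-adaptive tester with one-sided error that makes $O(\eps^{-CN(\eps^{-C})})$ queries.
\item For all sufficiently small $\eps$ we have $q_\calf(\eps)\ge \eps^{-N(\eps^{-1/40})/7}$.
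\end{enumerate}
\end{theorem}

When $N$ grows slowly, the two exponents agree up to a constant factor. Different clocks give the following.

\begin{theorem}\label{thm:hierarchy}
\begin{enumerate}
\item Each of the following is the query complexity of some family:
\[
\eps^{-\Theta(\log^*(1/\eps))},\qquad \eps^{-\Theta(\log\log(1/\eps))},\qquad \eps^{-\Theta(\log(1/\eps))},\qquad 2^{\eps^{-\Theta(1)}}.
\]
\item For every computable, nondecreasing, unbounded $g:\mathbb N\to\mathbb N$, some family is not polynomially testable but has $q_\calf(\eps)\le\eps^{-g(\lceil1/\eps\rceil)}$ for all small $\eps$.
\item There is no computable function $B$ such that every polynomially testable family satisfies $q_\calf(\eps)=O(\eps^{-B(\calf)})$.
\end{enumerate}
\end{theorem}

\paragraph{Techniques:}
We first allow several Boolean functions on the same space. One of them marks a subspace $H$, and the cosets of $H$ are wired into a circuit. Each wire carries an affine subspace. Most gates copy their input, but a gate called a \emph{tick} also intersects it with a dense filter. Local axioms ensure that a path with many ticks certifies many rings of the clock. In a circuit of size $\eps^{-O(1)}$, the subspace that is forced to reach the output therefore has codimension $O(N(\eps^{-O(1)})\log(1/\eps))$. We require the whole input to be periodic under that subspace. This gives the upper bound.

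For the lower bound, it is not enough that violations be rare, since an adaptive tester can learn the filters and solve the resulting linear system. So we make the input assert that two tables are shifts of each other, and we hide the shift as the odd vertex of a random parity system on a hypercube. The circuit forces the parity system to exist, yet the odd vertex is hard to find.

Finally, we pack all the functions into one Boolean function. The packing is anchored by a subdivided clique. We need a polynomial removal lemma for this graphic matroid, which we prove by the polynomial method.

\paragraph{Significance of problems/results:}
For a single forbidden subgraph there is a simple criterion: freeness is polynomially testable exactly when the subgraph is bipartite \cite{Alon}. Theorem~\ref{thm:complete} rules out any such criterion for families of linear patterns. It also rules out criteria that ask for an unbounded search, such as the existence of a finite obstruction or of a finite decomposition. Theorem~\ref{thm:hierarchy} shows that there is no gap above polynomial complexity. Each of these properties has one fixed local test, so none of this behaviour comes from an infinite list of constraints.

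\paragraph{Related works:}
Fox and Lov\'asz \cite{FL} proved that triangle-freeness is polynomially testable, and Fox, Lov\'asz and Sauermann \cite{FLS} extended this to cycles. Polynomial lower bounds for triangle-freeness appear in \cite{BX,FL}. For graphs, the characterization problem is discussed in \cite{AF} and surveyed in \cite{GSsurvey}. Gishboliner and Shapira \cite{GScycles} realize prescribed growth rates using \emph{infinite} families of cycles. A recent preprint \cite{OpenAI} shows that polynomial removal fails for a fixed ordered binary matrix.

Several ingredients are borrowed. The circuit is modelled on the undecidability of boundedness for Datalog programs \cite{GMSV}. Encoding a computation on pairs of elements is standard; see \cite{Braunfeld} for hereditary classes. The parity system is Tseitin's \cite{Tseitin}, its analysis through expansion goes back to Urquhart \cite{Urquhart}, and the hidden shift is a variant of Simon's problem \cite{Simon}. The anchor is a core, as in \cite{Alon}, for the matroid homomorphisms of \cite{BCSX}. Appendix~\ref{app:removal} uses the dimension counting of \cite{CLP,EG} inside random subspaces, in the spirit of \cite{FL}.

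\paragraph{Organization of this paper:}
Section~\ref{sec:overview} defines structures, states the main lemmas, and derives the theorems from them. Section~\ref{sec:repair} proves the upper bound for structures, and Section~\ref{sec:hard} the lower bound. Section~\ref{sec:encode} passes to Boolean functions. The appendices give the clock axioms and the removal lemma for the anchor.

\section{Additional definitions, results, and overview of proofs}\label{sec:overview}

Fix a clock. Constants may depend on it. All vector spaces are finite and over $\F_2$. We identify sets with their indicator functions, and the \emph{density} of a set is always taken in the whole ambient space. A function is \emph{$h$-periodic} if it is invariant under translation by $h$, and \emph{$K$-periodic} if this holds for all $h\in K$.

\subsection{Structures}

The clock enters only through the next lemma, proved in Appendix~\ref{app:clock}.

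\begin{lem}\label{lem:clock}
One can compute a universal first-order sentence $\Theta$, without equality, about finitely many unary and binary relations. These include a unary relation $\rel{Tick}$ and a binary relation $\prec$ that occurs only in hypotheses. Moreover:
\begin{enumerate}
\item[(i)] In a model with at most $n$ elements, every path $x_0\prec x_1\prec\cdots$ contains at most $N(n)+1$ ticks.
\item[(ii)] For each integer $t\ge1$ there is a model on $\{0,\dots,\ell\}$, with $1\le\ell\le(t+1)^2$, in which $\prec$ is the successor relation and exactly $N(t)$ of $1,\dots,\ell$ are ticks.
\end{enumerate}
\end{lem}

To the symbols of $\Theta$ we add unary symbols $\rel{End},\rel{Last}$ and binary symbols $\rel{Filt},\rel{Next},\rel{Dir},\rel{Pair}$. We read a unary statement $R(x)$ as $R(x,x)$.

\begin{defn}
A \emph{structure} on a space $V$ consists of a set $S\subseteq V$ and \emph{coarse} sets $H,C_1,C_2,D_1,D_2\subseteq V$ and $B_R\subseteq V$, one for each symbol $R$. The distance between two structures is the fraction of points at which some set differs.

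For $i=1,2$, a point $y$ is an \emph{$i$-th name} of $x$ if $y\in C_i$ and $x+y\in D_i$. A \emph{node} is a point with names of both kinds. For nodes $x,x'$, the statement $R(x,x')$ means that $y+y'\in B_R$, where $y$ is a first name of $x$ and $y'$ is a second name of $x'$. A node is \emph{flat} if it occurs in a pair of $\prec$ or of $\rel{Filt}$.
\end{defn}

A structure is \emph{valid} if $H\neq\emptyset$ and the following axioms hold. Relations are asserted only of nodes.
\begin{enumerate}
\item[(A1)] If $h\in H$, then every coarse set, including $H$, is $h$-periodic.
\item[(A2)] Two $i$-th names of the same point differ by an element of $H$.
\item[(A3)] The nodes satisfy $\Theta$, and there are no nodes with $y\prec x$ and $\rel{Filt}(x,z)$.
\item[(A4)] If $x_1,x_2,x_3\in S$, $x_1$ is flat, and $x_1+x_2,\,x_1+x_3\in H$, then $x_1+x_2+x_3\in S$.
\item[(A5)] Let $x=x_1+x_2+x_3$, where $x_i\in S$ and $x_i\prec x$. If $x$ is not a tick, then $x\in S$. If $x$ is a tick, then $x\in S$ provided that also $x=x_4+x_5+x_6$, where $x_i\in S$ and $\rel{Filt}(x_i,x)$ for $i=4,5,6$.
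\end{enumerate}
The remaining axioms apply to every $s\in S$ with $\rel{End}(s)$.
\begin{enumerate}
\item[(A6)] If $s'\in S$ and $s+s'\in H$, then $S$ is $(s+s')$-periodic.
\item[(A7)] Let $w,w'\in S$ with $w+w'\in H$, and let $x'=x+s+w$. If $\rel{Next}(x,x')$ and $\rel{Dir}(w,x')$, then
\[ S(x)+S(x+w+w')\equiv S(x')+S(x'+w+w')\pmod 2.\]
\item[(A8)] If $z\in S$, $\rel{Last}(z)$ and $\rel{Pair}(x,x+s+z)$, then $S(x)=S(x+s+z)$.
\end{enumerate}

When $H\ne\emptyset$, axioms (A1) and (A2) make $H$ a subspace and make the relations well defined on its cosets. Axioms (A4) and (A5) describe the circuit, (A7) the parity system, and (A8) the shift.

Give every node mentioned in an axiom two extra variables for its names. The axioms then become finitely many \emph{clauses}. Each clause restricts the values of the sets at boundedly many \emph{nonzero} linear forms in boundedly many variables. Its \emph{violation probability} is taken over a uniformly random assignment to the variables.

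\begin{obs}\label{obs:shift}
Translating $S$ by an element of $H$ preserves validity.
\end{obs}
\begin{proof}
In (A4)--(A8), translate by that element each of the free variables at which $S$ is read, other than names. Every argument of $S$ is a sum of an odd number of these variables, so it is translated too. The coarse conditions do not change.
\end{proof}

\subsection{Overview of proofs}

Theorem~\ref{thm:main} rests on three lemmas, proved in the next three sections.

\begin{lem}\label{lem:repair}
There is a constant $C_1\ge1$ such that the following holds for $0<\gamma\le1/2$. Suppose that $H$ has density at least $\gamma$ and that every clause has violation probability at most $\gamma^{C_1N(2/\gamma)}$. Then the structure is within distance $\gamma$ of a valid one.
\end{lem}

\begin{lem}\label{lem:hard}
Let $k,t\ge1$ be integers and let $T=kN(t)$. There are two distributions, \textsc{yes} and \textsc{no}, on structures on a common space. All these structures satisfy (A1) with the same subspace $H$, of index $I=O(k^5t^{15})$. As $T\to\infty$:
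\begin{enumerate}
\item[(a)] every \textsc{yes} structure is valid;
\item[(b)] with probability $1-o(1)$, a \textsc{no} structure is $2^{-k}/(100I)$-far from valid;
\item[(c)] an adaptive algorithm that reads all the sets at $2^{T/3}$ points distinguishes the distributions with advantage $o(1)$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:encode}
One can compute a family $\calf$, a space $E$, and a rule that turns a structure $\sigma$ on $V$ into a function $\Enc(\sigma):E\times V\to\{0,1\}$. The value at $(u,v)$ depends only on $u$ and on which sets contain $v$. There are constants $c>0$ and $C_2\ge3$ such that:
\begin{enumerate}
\item[(a)] If $\sigma$ is valid, then $\Enc(\sigma)$ is $\calf$-free.
\item[(b)] Suppose that $\sigma$ satisfies (A1), that $H$ is a subspace of index $I$, and that $\sigma$ is $\eta$-far from valid, where $\eta\le1/(100I)$. Then $\Enc(\sigma)$ is $c\eta$-far from $\calf$-free.
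\item[(c)] Let $\eps\le1/2$ and $0<\eta\le\eps^{C_2}$. Suppose that $f$ is $\eps$-far from $\calf$-free and has $\calf$-density at most $\eta^{C_2}$. Then, after a linear change of coordinates, $f$ is within distance $\eta$ of some $\Enc(\sigma)$. In $\sigma$, the set $H$ has density at least $\eps^{C_2}$ and every clause has violation probability at most $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\calf$ from Lemma~\ref{lem:encode}. For the first part, put $\gamma=\eps^{C_2}$ and $\eta=\gamma^{C_1N(2/\gamma)}$. Suppose that an $\eps$-far function $f$ has $\calf$-density at most $\eta^{C_2}$. Apply Lemma~\ref{lem:encode}(c), then Lemma~\ref{lem:repair}, then Lemma~\ref{lem:encode}(a). They put $f$ within distance $\eta+\gamma<\eps$ of an $\calf$-free function, a contradiction. The tester samples $O(\eta^{-C_2})$ linear maps and rejects if it sees a pattern.

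For the second part, apply Lemma~\ref{lem:hard} with $k=\lfloor\frac12\log_2(1/\eps)\rfloor$ and $t=\lfloor\eps^{-1/40}\rfloor$. Then $2^{-k}/(100I)\ge\eps^{7/8+o(1)}$. So for small $\eps$, encoded \textsc{yes} structures are $\calf$-free, and almost all encoded \textsc{no} structures are $\eps$-far from $\calf$-free. A query to the encoding reads the structure at one point. Hence $q_\calf(\eps)\ge2^{kN(t)/3}\ge\eps^{-N(t)/7}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Given $\calf$, $n$, a rational $\eps$ and an integer $q$, the existence of a $q$-query tester on $\F_2^n$ is a finite linear program over decision trees. So it is decidable. Polynomial testability says that for some $C$, and for all $n$ and $j\ge2$, there is a tester with $j^C$ queries for $\eps=1/j$. This is a $\Sigma^0_2$ statement.

Deciding whether a given recursively enumerable set is finite is $\Sigma^0_2$-complete \cite{Soare}. Build a clock that enumerates the set and rings once for each new element. By Theorem~\ref{thm:main}, its family is polynomially testable exactly when $N$ is bounded, that is, when the set is finite.
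\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
For the first part, use counters to build clocks with $N(t)$ of order $\log^*t$, $\log\log t$, $\log t$ and $t$, and apply Theorem~\ref{thm:main}.

For the second part, let $s_i$ be the least $s$ with $g(s)\ge i^2$. After its initial ring, let the clock ring infinitely often, but delay the $i$-th further ring until after time $2^{s_i}$. Then $N$ is unbounded and $N(2^s)\le\sqrt{g(s)}+1$. Since $\eps^{-C}\le2^{1/\eps}$ for small $\eps$, Theorem~\ref{thm:main} gives the claim.

For the third part, let a clock simulate a given machine and ring once per simulated step. If the machine halts after $s$ steps, the family is polynomially testable and $s\le7B(\calf)$. So $B$ would solve the halting problem.
\end{proof}

\section{Nearly valid structures can be repaired}\label{sec:repair}

In this section we prove Lemma~\ref{lem:repair}. We begin by turning many approximate periods into exact ones.

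\begin{lem}\label{lem:period}
Let $F$ be a function on $V$, and let $A\subseteq V$ have density at least $\rho$. Suppose that $\Pr_{a\in A,\,y\in V}[F(y+a)\ne F(y)]\le\eta$. Then $F$ is within distance $12\eta/\rho$ of a $K$-periodic function, for a subspace $K\subseteq\mathrm{span}(A)$ of density at least $\rho/2$.
\end{lem}
\begin{proof}
The function $\mathrm{err}(a)=\Pr_y[F(y+a)\ne F(y)]$ is subadditive. Let $A'$ consist of $0$ and all $a\in A$ with $\mathrm{err}(a)\le2\eta$. It has density at least $\rho/2$. Let $K$ be its span.

Write $x\in K$ as a shortest sum $a_1+\dots+a_d$ of elements of $A'$. The sets $a_1+\dots+a_{3j}+A'$, for $0\le j\le d/3$, are disjoint, since otherwise the sum could be shortened. Thus $d\le6/\rho$ and $\mathrm{err}(x)\le12\eta/\rho$. Replacing $F$ by its most common value on each coset of $K$ changes at most an $\E_{x\in K}\mathrm{err}(x)$ fraction of its values.
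\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Put
\[
\nu=N(2/\gamma)+1,\qquad \theta=\gamma^2/4,\qquad \rho=\theta^{\nu+1}/2,\qquad \delta=\gamma^{C_1N(2/\gamma)} .
\]
Call a quantity \emph{large} if it is at least $\rho^{O(1)}$, and \emph{negligible} if it is at most $\delta\rho^{-O(1)}$. The implied constants do not depend on $C_1$. Since $\rho\ge\gamma^{13N(2/\gamma)}$, we can choose $C_1$ so that every negligible quantity below is less than a tenth of every large one.

We use two principles repeatedly. First, a negligible change to the structure keeps all violation probabilities negligible, because the forms in the clauses are nonzero. Second, suppose the sets mentioned in a clause are $K$-periodic, for a subspace $K$ of large density. Then one violation gives a large violation probability, by translating each variable within its coset of $K$. So in that case the clause holds exactly.

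\emph{Step 1: the coarse sets.} Apply Lemma~\ref{lem:period} to the tuple of coarse sets, with $A=H$, using (A1). After a negligible change they are all periodic under a subspace of density at least $\gamma/2$. Then (A1)--(A3) hold exactly. The new $H$ is nonempty, so it is a subspace, and its index is at most $2/\gamma$.

For a coset $q$ of $H$, write $S_q=S\cap q$. Let $h(q)$ be the largest number of ticks among $x_1,\dots,x_j$, over all paths $x_0\prec\dots\prec x_j\in q$. Put $h(q)=0$ if there is no such path. The cosets of nodes form a model of $\Theta$, so $h(q)\le\nu$ by Lemma~\ref{lem:clock}(i).

From now on we may condition the variables of a clause to lie in prescribed cosets, with correct names. This event has large probability, so violation probabilities stay negligible.

\emph{Step 2: a dense output.} Suppose that some coset $q$ with $\rel{End}(q)$ has $S_q$ of density at least $\rho$. By (A6) and averaging, there is $s\in S_q$ such that Lemma~\ref{lem:period} applies to $F=S$ and $A=S_q+s\subseteq H$ with negligible $\eta$. After a negligible change, the whole structure is periodic under a subspace of $H$ of large density. It is then valid, and we are done. So assume that $S_q$ has density less than $\rho$ whenever $\rel{End}(q)$ holds.

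\emph{Step 3: rounding the wires.} Let $q$ be a flat coset for which $S_q$ has density at least $\rho$. By (A4) and averaging, there is $s\in S_q$ such that Lemma~\ref{lem:period} applies to $F=S_q$ and $A=S_q+s$ with negligible $\eta$. This replaces $S_q$ by a nonempty subset of $q$ with a period subspace of large density. By the two principles, the new set is closed under sums of three elements. So it is an affine subspace. Do this for all such $q$; the total change is negligible.

\emph{Step 4: erasing.} Erase $S_q$ whenever its density is below $\theta^{1+h(q)}$. This changes at most a $(2/\gamma)\theta=\gamma/2$ fraction of the points. Every threshold is at least $2\rho$. Hence every surviving flat $S_q$ was rounded, which gives (A4). Also, all $\rel{End}$ cosets are now empty, so (A6)--(A8) are vacuous.

It remains to check (A5). Take an instance whose inputs lie in surviving sets $S_{q_i}$ and whose output $x$ lies in a coset $q$. If $q$ is not a tick, let $Z=S_{q_1}+S_{q_2}+S_{q_3}$. This affine subspace has density at least $\theta^{1+h(q_1)}\ge\theta^{1+h(q)}$. If $q$ is a tick, let
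\[
Z=(S_{q_1}+S_{q_2}+S_{q_3})\cap(S_{q_4}+S_{q_5}+S_{q_6}).
\]
Here $h(q_4)=0$ by (A3), and $h(q)\ge h(q_1)+1$. Since $Z$ contains $x$, its density is at least $\theta^{1+h(q_1)}\cdot\theta\ge\theta^{1+h(q)}$.

In both cases each point of $Z$ is represented with large probability, because the $S_{q_i}$ are affine subspaces of large density. So before erasing, $Z\setminus S_q$ had negligible density. Then $S_q$ had density at least $\rho$, so it was an affine subspace. It contained more than half of $Z$, and hence all of $Z$. Therefore it was not erased, and $x\in S$.
\end{proof}

\section{Valid structures are hard to recognize}\label{sec:hard}

In this section we prove Lemma~\ref{lem:hard}. Put $r=N(t)$, and split $\{1,\dots,T\}$ into blocks $J_1,\dots,J_r$ of size $k$. Take the model $\{0,\dots,\ell\}$ from Lemma~\ref{lem:clock}(ii), and let $r(i)$ be the number of ticks among $1,\dots,i$.

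\subsection{The construction}

We first describe the structure in terms of \emph{classes}, each with a \emph{content} contained in $\F_2^T$. For $0\le j\le T$ there are the following classes.
\begin{itemize}
\item $G_{j,i}$, for $0\le i\le\ell$. Its content is the subspace of vectors vanishing on $(J_1\cup\dots\cup J_{r(i)})\setminus\{j\}$.
\item $P_{j,b}$, for $1\le b\le r$. Its content is the subspace of vectors vanishing on $J_b\setminus\{j\}$.
\end{itemize}
Thus $Z_0:=G_{0,\ell}$ has content $\{0\}$, and $G_{j,\ell}$ has content $\{0,e_j\}$ for $j\ge1$.

There are also classes $Z_1,\dots,Z_T,A,A'$ with random contents. Choose $v^*\in\F_2^T$ uniformly. Label the edges of the cube $\F_2^T$ by bits, writing $Y_i(v)$ for the label of $\{v,v+e_i\}$. Choose the labels uniformly subject to
\[
Y_1+\dots+Y_T=1_{\{0\}}+1_{\{v^*\}}\pmod 2.
\]
A path from $0$ to $v^*$ shows that this is possible. The content of $Z_i$ is $1_{\{0\}}+Y_1+\dots+Y_i$, so the content of $Z_T$ is $\{v^*\}$. The content of $A$ is a uniformly random function $\alpha$. The content of $A'$ is $\beta$, where $\beta(v)=\alpha(v+v^*)$ under \textsc{yes}, and $\beta$ is an independent uniformly random function under \textsc{no}.

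Give $G_{j,i}$ level $i$, and all other classes level $0$. Pull back the relations of $\Theta$, other than $\prec$, along the level map. The remaining relations hold exactly in the following cases:
\begin{gather*}
G_{j,i-1}\prec G_{j,i},\qquad \rel{Filt}(P_{j,b},G_{j,i})\ \text{ if $i$ is the $b$-th tick among $1,\dots,\ell$},\\
\rel{Next}(Z_{i-1},Z_i),\quad \rel{Dir}(G_{i,\ell},Z_i),\quad \rel{End}(Z_0),\quad \rel{Last}(Z_T),\quad \rel{Pair}(A,A').
\end{gather*}
Since $\Theta$ has no equality and uses $\prec$ only in hypotheses, the classes satisfy (A3).

There are $O(kt^3)$ classes. Add classes of level $0$ with empty content, so that the classes can be identified with a field $\K$ of characteristic $2$ and size $O(kt^3)$. For $p\in\K^3$ put $\cl(p)=p_3+p_1p_2$.

\begin{claim}\label{clm:sum}
For any classes $\lambda_1,\lambda_2,\lambda_3$, every $p\in\K^3$ is a sum of three points with these classes.
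\end{claim}
\begin{proof}
With $\mu=p_3+\lambda_1+\lambda_2+\lambda_3$, use $(1,\mu,\mu+\lambda_1)$, $(0,p_2+\mu,\lambda_2)$ and $(p_1+1,0,\lambda_3)$.
\end{proof}

Let $V=\K^3\times\K\times\K\times\F_2^T$, and let $H$ be the last factor, so that $I=|\K|^5$. Modulo $H$, put
\begin{gather*}
C_1=\{(0,\lambda,0)\},\quad D_1=\{(p,\cl(p),0)\},\quad C_2=\{(0,0,\lambda)\},\quad D_2=\{(p,0,\cl(p))\},\\
B_R=\{(0,\lambda,\lambda'):R(\lambda,\lambda')\}.
\end{gather*}
The nodes are exactly the points $(p,0,0,v)$, which we write as $(p,v)$. Their names are unique modulo $H$, and their relations are those of their classes. Let $S$ consist of the nodes $(p,v)$ with $v$ in the content of $\cl(p)$.

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:hard}(a)]
We have checked (A1)--(A3). The contents of flat classes are subspaces, which gives (A4). The content of $G_{j,i}$ is that of $G_{j,i-1}$, intersected at a tick with that of the filter. This gives (A5). The content of $Z_0$ is $\{0\}$, which gives (A6).

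In (A7), the last coordinates of $s$ are $0$, and those of $w,w'$ lie in $\{0,e_i\}$. The axiom is trivial if $w=w'$. Otherwise it says that $Y_i(v)=Y_i(v+e_i)$, which is true. Finally, (A8) says that $\alpha(v)=\beta(v+v^*)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hard}(b)]
By Hoeffding's inequality and a union bound, the following holds with probability $1-o(1)$: for every $z$, we have $\alpha(v)\ne\beta(v+z)$ for at least a quarter of all $v$. Assume this, and suppose that a valid structure, with sets $H',S',\dots$, differs from ours in at most $2^{T-k}/100$ points.

Two distinct subspaces differ in at least half the points of the larger one, so $H'=H$. By (A1), all the coarse sets agree with ours.

Consider a coset of class $G_{j,0}$ or $P_{j,b}$. Its content has at least $2^{T-k}$ points, and $S'$ contains $99\%$ of them. By (A4), $S'$ contains all of them. Now use (A5) and Claim~\ref{clm:sum}, writing $v=v+0+0$. By induction on $i$, the set $S'$ contains the intended content on every coset of class $G_{j,i}$.

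On a coset of class $Z_0$, the set $S'$ contains no $v\ne0$. Indeed, (A6) would make $S'$ periodic under such a $v$, which is nonzero on some block $J_b$. On a coset of class $P_{0,b}$, the set $S'$ would then contain the content and a disjoint translate of it. This is too many changes.

Let $p_0$ have class $Z_0$. By Claim~\ref{clm:sum} we can choose successively $p_i$ of class $Z_i$, $u_i$ of class $Z_0$ and $g_i$ of class $G_{i,\ell}$, with $p_i=p_{i-1}+u_i+g_i$. Apply (A7) with $s=(u_i,0)$, $w=(g_i,0)$ and $w'=(g_i,e_i)$. It gives
\[
S'(p_{i-1},v)+S'(p_{i-1},v+e_i)\equiv S'(p_i,v)+S'(p_i,v+e_i)\pmod 2
\]
for all $v$. Summing over the pairs $\{v,v+e_i\}$ shows that the size of $S'$ has the same parity on the cosets $p_{i-1}$ and $p_i$. This size is $1$ on $p_0$. So $S'$ contains some point $(p_T,z)$.

Finally, write $p_T=a+a'+u$, with classes $A$, $A'$ and $Z_0$. By (A8), $S'(a,v)=S'(a',v+z)$ for all $v$. Then $\alpha(v)=\beta(v+z)$ for $98\%$ of all $v$, a contradiction.
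\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hard}(c)]
We may assume that the algorithm is deterministic and makes $q\le2^{T/3}$ queries. We may also let a query name a vertex $v$ of the cube and return $\alpha(v)$, $\beta(v)$ and the labels of all edges at $v$. These determine the structure at every point whose last coordinate is $v$.

Let $X$ be a set of at most $q$ vertices, and delete the edges that meet $X$. A set of at most half the vertices of the cube has at least as many boundary edges as vertices \cite{Harper}. So the components of at most half the size of the cube have at most $2qT$ vertices in total. For large $T$, the remaining vertices form one giant component. Call a vertex \emph{safe} for $X$ if it lies in this component and not in $X+X$. All but $q^2+2qT$ vertices are safe. A vertex that is safe for $X$ is safe for every subset of $X$.

Condition on $v^*=z$, where $z$ is safe for $X$. The answers on $X$ then have a distribution $\mu_X$ that depends neither on $z$ nor on the choice between \textsc{yes} and \textsc{no}. For the labels, this is because flipping along a path inside the giant component moves $v^*$ and changes no edge at $X$. For the tables, it is because $X$ and $X+z$ are disjoint, so all the values read are independent and uniform.

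The distributions $\mu_X$ are consistent under restriction. They therefore define a single probability distribution on transcripts, in which a transcript with query set $X$ has the $\mu_X$-probability of its answers. Under both \textsc{yes} and \textsc{no}, every transcript has at least $1-(q^2+2qT)2^{-T}$ times this probability. So the two transcript distributions are within total variation distance $(q^2+2qT)2^{-T}=o(1)$.
\end{proof}

\section{One Boolean function suffices}\label{sec:encode}

In this section we prove Lemma~\ref{lem:encode}. The difficulty is that the property must be linear-invariant, so the factor $E$ has to be located from the function itself.

\subsection{The anchor}

Let $\Gamma$ be the graph obtained from the complete graph $K_r$, $r\ge3$, by replacing each edge with a path of length $3$. It has girth $9$, and every edge lies on a $9$-cycle. A \emph{copy} of $\Gamma$ in a set $A\subseteq V$ is a map from the vertices of $\Gamma$ to $V$ under which the two ends of every edge have their sum in $A$. The \emph{span} of the copy is the span of these edge sums. The \emph{$\Gamma$-density} of $A$ is the probability that a random map is a copy. Having no copy is $\Gamma$-freeness in the sense of \cite{BCSX}. We prove the following in Appendix~\ref{app:removal}.

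\begin{prop}\label{prop:removal}
For each $r$ there is $C_0$ such that, for $\eps\le1/2$, every set that is $\eps$-far from $\Gamma$-free has $\Gamma$-density at least $\eps^{C_0}$.
\end{prop}

View the edges of $\Gamma$ as vectors of weight two, indexed by its vertices. Let $\Phi$ be a minimal set of these vectors that contains a copy of $\Gamma$. Let $E$ be its span and $m=\dim E$. By minimality, every copy in $\Phi$ uses all of $\Phi$. By the girth, no sum of $1$, $3$, $5$ or $7$ elements of $\Phi$ vanishes.

In particular, a copy in $\Phi$ keeps the $r$ branch vertices distinct, so $2^m\ge r$. Deleting one edge from each complete subdividing path in $\Phi$ leaves a forest, so $|\Phi|\le2m$.

For $u\in E$, let $\|u\|$ be the least number of elements of $\Phi$ with sum $u$. At most $(2m+1)^j$ points have $\|u\|\le j$. So by taking $r$ large we can make the maximum of $\|u\|$ exceed any given constant, and all smaller values are then attained. Choose $\Lambda=\{\lambda_1,\lambda_2,\dots\}\subseteq E$ with $\|\lambda_j\|=10\cdot2^j$. It is to consist of a set $\Psi$ of three points, and one further point $a_B$ for each set $B\ne H$ of a structure, including $B=S$. By the triangle inequality, every nonempty subset of $\Lambda$ has a sum of norm at least $20$.

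\begin{claim}\label{clm:anchor}
(i) The edge sums of any copy of $\Gamma$ in $\Phi\cup\Lambda$ form exactly the set $\Phi$. (ii) If $\Psi+u\subseteq\Phi\cup\Lambda$, then $u=0$.
\end{claim}
\begin{proof}
(i) The edge sums around a $9$-cycle add up to zero. Those in $\Lambda$ have a sum of norm at most $9$, so they cancel in pairs. An odd number of elements of $\Phi$ therefore sum to zero, and this number must be $9$. So the copy lies in $\Phi$.

(ii) For distinct $\psi,\psi'\in\Psi$, the points $\psi,\psi',\psi+u,\psi'+u$ sum to zero. Again those in $\Lambda$ cancel in pairs, so $u\in\{0,\psi+\psi'\}$. This holds for all three pairs, so $u=0$.
\end{proof}

\subsection{The encoding and the patterns}

Define
\[
\Enc(\sigma)(u,v)=\begin{cases}
H(v)&\text{if }u\in\Phi,\\
1&\text{if }u\in\Psi,\\
B(v)&\text{if }u=a_B,\\
0&\text{otherwise.}
\end{cases}
\]
Let $f:W\to\{0,1\}$ be any function on a vector space. A linear map $L:E\to W$ is a \emph{good frame} for $f$ if the following hold.
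\begin{enumerate}
\item[(F0)] $f(L\phi)=1$ for all $\phi\in\Phi$.
\item[(F1)] For every $x\in W$ there is $\pi(x)\in E$ with
$\Psi\subseteq\{u: f(x+L(\pi(x)+u))=1\}\subseteq\Phi\cup\Lambda$.
\item[(F2)] $\pi(x+y)=\pi(x)+\pi(y)$ for all $x,y$.
\item[(F3)] For $v\in V:=\ker\pi$, the value $H(v):=f(L\phi+v)$ is the same for all $\phi\in\Phi$. Together with the sets $B(v):=f(La_B+v)$, it satisfies (A1)--(A8).
\end{enumerate}
By Claim~\ref{clm:anchor}(ii), $\pi(x)$ is unique when it exists, and then $\pi(x+Lu)=\pi(x)+u$. So a good frame has $\pi\circ L=\mathrm{id}$, and it exhibits $f$ as the encoding of a valid structure on $W=L(E)\oplus V$.

These conditions are local. For a suitable constant $D$, \emph{checking $L$ at $x_1,\dots,x_D$} means checking (F0), checking (F1) at each $x_i$ and at $x_1+x_2$, checking (F2) at $x_1,x_2$, and checking (F3) with the points $v_i=x_i+L\pi(x_i)$ as variables. This reads $f$ only on the span of $L(E)$ and the $x_i$. A frame is good exactly when no check fails.

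Our property is:
\begin{center}
\emph{the span of every copy of $\Gamma$ in $f^{-1}(1)$ contains the image of a good frame.}
\end{center}
It is given by a finite family $\calf$, as follows. There is a constant number $J$ of linear maps from $E$ to the span of the edge vectors of $\Gamma$. For a given copy, they yield all the candidate frames. Take one variable for each vertex of $\Gamma$, and $D$ further variables for each of the $J$ candidates. Let $\calf$ consist of the tables on the span of these variables in which the copy is present and every candidate fails its own check. All the choices made so far can be found by finite search, so $\calf$ is computable. Note that $\Gamma$-free functions are $\calf$-free.

\begin{proof}[Proof of Lemma~\ref{lem:encode}(a)]
By Claim~\ref{clm:anchor}(i), the span of a copy in $\Enc(\sigma)$ lies in $E\times H$ and projects onto $E$. So it contains the image of a map $Lu=(u,h(u))$ with $h:E\to H$ linear. This frame satisfies (F0)--(F2), with $\pi$ the projection onto $E$. It decodes to $\sigma$ with each set translated by an element of $H$. By (A1) and Observation~\ref{obs:shift}, the frame is good.
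\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:encode}(c)]
By Proposition~\ref{prop:removal}, $f$ has $\Gamma$-density at least $\eps^{C_0}$. Let $p(L)$ be the probability that a random check of $L$ fails. Given a copy, the probability of seeing a pattern is the product of $p(L)$ over the $J$ candidates. So for $C_2$ large, some frame has
\[
p(L)\le(\eta^{C_2}\eps^{-C_0})^{1/J}\le\eta^2 .
\]
By the linearity test \cite{BLR}, there is a linear map $\pi^*$ such that $\pi$ is defined and equal to $\pi^*$ outside a set of density $O(\eta^2)$. The identity $\pi(x+Lu)=\pi(x)+u$ gives $\pi^*\circ L=\mathrm{id}$.

Define a structure $\sigma$ on $V=\ker\pi^*$ by the formulas in (F3), using one fixed $\phi$. The tuple $(v_i)$ in a random check is within total variation distance $O(\eta^2)$ of uniform on $V^D$. Hence each clause has violation probability $O(\eta^2)$, and $f$ is within distance $O(\eta^2)$ of $\Enc(\sigma)$. Both bounds are at most $\eta$ when $C_2$ is large.

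It follows that $\Enc(\sigma)$ has $\Gamma$-density at least $\eps^{C_0}-O(\eta)\ge\eps^{C_2}$. By Claim~\ref{clm:anchor}(i), all edge sums of its copies lie in $\Phi\times H$. So $H$ has density at least $\eps^{C_2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:encode}(b)]
Let $f=\Enc(\sigma)$, and let $g$ be $\calf$-free and within distance $c\eta$ of $f$. We decode $g$ to a valid structure close to $\sigma$.

First, $g(0)=0=f(0)$. Otherwise a constant map would be a copy with span $\{0\}$, whereas good frames are injective. Choose a random linear $h:E\to H$, and put $s(u)=(u,h(u))$. For $u\ne0$, the point $s(u)$ is uniform in $\{u\}\times H$. Since $4^mIc\eta<1$ for small $c$, some choice of $h$ gives $g\circ s=f\circ s$ on all of $E$. Then $g$ has a copy of $\Gamma$ with span $s(E)$. So it has a good frame $L=s\circ\tau$, for some linear $\tau:E\to E$.

By (F0), $\tau(\Phi)\subseteq\Phi\cup\Lambda$. Claim~\ref{clm:anchor}(i) gives $\tau(\Phi)=\Phi$. Thus $\tau$ is invertible and preserves $\|\cdot\|$. By (F1) at $x=0$, we have $\tau(\Psi)\subseteq\Phi\cup\Lambda$. Each point of $\Lambda$ is the only point of $\Phi\cup\Lambda$ with its norm, so $\tau$ fixes $\Psi$ pointwise.

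For more than half of the points $x=(u,v)$, the functions $f$ and $g$ agree on $x+s(E)$. For these, (F1) gives $u+\tau\pi(x)+\Psi\subseteq\Phi\cup\Lambda$, so $\tau\pi(x)=u$. By linearity this holds for all $x$. Hence $\ker\pi=\{0\}\times V$, and $g$ vanishes on $\{u\}\times V$ for $u\notin\tau(\Phi\cup\Lambda)$.

Let $H'$ and $B'$ be the sets of the valid structure decoded from $g$. The subspace $H'$ is within distance $2^mc\eta$ of $H$, so $H'=H$. Now let $B\ne H$. If $\tau a_B=a_B$, then $B'+h(a_B)$ is within distance $2^mc\eta$ of $B$. Otherwise, comparing norms shows that $\tau a_B\notin\Phi\cup\Lambda$ and $a_B\notin\tau(\Phi\cup\Lambda)$. Then $f$ vanishes on $\{\tau a_B\}\times V$ and $g$ vanishes on $\{a_B\}\times V$. So both $B$ and $B'$ have density at most $2^mc\eta$.

In either case $B'+h(a_B)$ is within distance $2^{m+1}c\eta$ of $B$. These translations preserve validity, by (A1) and Observation~\ref{obs:shift}. So $\sigma$ is within distance $O(c\eta)$ of a valid structure, which is impossible for small $c$.
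\end{proof}

\section{Conclusions and future work}

Finitely many linear patterns are enough to tie the query complexity of a property to the behaviour of an arbitrary Turing machine. An effective classification of polynomial testability is therefore possible only for restricted classes of patterns.

Our families use both zeros and ones, and axiom (A5) depends on this. The theorems say nothing about monotone families, or about a single forbidden matroid. It would be interesting to know whether polynomial testability is decidable there. The dimension of our patterns also grows with the clock. For each fixed dimension there are only finitely many families, and one may hope to classify those of very small dimension.

\begin{thebibliography}{99}\small\setlength{\itemsep}{0pt}
\bibitem{Alon} N. Alon. Testing subgraphs in large graphs. \emph{Random Structures Algorithms} 21 (2002).
\bibitem{AF} N. Alon and J. Fox. Easily testable graph properties. \emph{Combin. Probab. Comput.} 24 (2015).
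\bibitem{BCSX} A. Bhattacharyya, V. Chen, M. Sudan and N. Xie. Testing linear-invariant non-linear properties. arXiv:0809.2378.
\bibitem{BFHHL} A. Bhattacharyya, E. Fischer, H. Hatami, P. Hatami and S. Lovett. Every locally characterized affine-invariant property is testable. \emph{STOC} 2013.
\bibitem{BGRS} A. Bhattacharyya, E. Grigorescu, P. Raghavendra and A. Shapira. Testing odd-cycle-freeness in Boolean functions. arXiv:1105.1325.
\bibitem{BGS} A. Bhattacharyya, E. Grigorescu and A. Shapira. A unified framework for testing linear-invariant properties. arXiv:1010.5016.
\bibitem{BX} A. Bhattacharyya and N. Xie. Lower bounds for testing triangle-freeness in Boolean functions. \emph{Comput. Complexity} 24 (2015).
\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. System Sci.} 47 (1993).
\bibitem{Braunfeld} S. Braunfeld. The undecidability of joint embedding and joint homomorphism for hereditary graph classes. arXiv:1903.11932.
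\bibitem{CLP} E. Croot, V. Lev and P. Pach. Progression-free sets in $\mathbb Z_4^n$ are exponentially small. \emph{Ann. of Math.} 185 (2017).
\bibitem{EG} J. Ellenberg and D. Gijswijt. On large subsets of $\F_q^n$ with no three-term arithmetic progression. \emph{Ann. of Math.} 185 (2017).
\bibitem{FL} J. Fox and L. M. Lov\'asz. A tight bound for Green's arithmetic triangle removal lemma in vector spaces. arXiv:1606.01230.
\bibitem{FLS} J. Fox, L. M. Lov\'asz and L. Sauermann. A polynomial bound for the arithmetic $k$-cycle removal lemma in vector spaces. arXiv:1709.04440.
\bibitem{GMSV} H. Gaifman, H. Mairson, Y. Sagiv and M. Vardi. Undecidable optimization problems for database logic programs. \emph{J. ACM} 40 (1993).
\bibitem{GScycles} L. Gishboliner and A. Shapira. A generalized Tur\'an problem and its applications. \emph{STOC} 2018.
\bibitem{GSsurvey} L. Gishboliner and A. Shapira. Polynomial property testing. \emph{Comput. Sci. Rev.} 58 (2025).
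\bibitem{Green} B. Green. A Szemer\'edi-type regularity lemma in abelian groups, with applications. \emph{Geom. Funct. Anal.} 15 (2005).
\bibitem{Harper} L. Harper. Optimal assignments of numbers to vertices. \emph{J. SIAM} 12 (1964).
\bibitem{KS} T. Kaufman and M. Sudan. Algebraic property testing: the role of invariance. \emph{STOC} 2008.
\bibitem{KSV} D. Kr\'al', O. Serra and L. Vena. A removal lemma for systems of linear equations over finite fields. arXiv:0809.1846.
\bibitem{OpenAI} OpenAI. Polynomial removal fails for ordered binary matrices. Preprint, github.com/openai/math, 2026.
\bibitem{Shapira} A. Shapira. A proof of Green's conjecture regarding the removal properties of sets of linear equations. arXiv:0807.4901.
\bibitem{Simon} D. Simon. On the power of quantum computation. \emph{SIAM J. Comput.} 26 (1997).
\bibitem{Soare} R. Soare. \emph{Recursively Enumerable Sets and Degrees}. Springer, 1987.
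\bibitem{TZ} J. Tidor and Y. Zhao. Testing linear-invariant properties. arXiv:1911.06793.
\bibitem{Tseitin} G. Tseitin. On the complexity of derivation in propositional calculus. \emph{Studies in Constructive Mathematics and Mathematical Logic II}, 1968.
\bibitem{Urquhart} A. Urquhart. Hard examples for resolution. \emph{J. ACM} 34 (1987).
\end{thebibliography}

\appendix

\section{The clock axioms}\label{app:clock}

\begin{proof}[Proof of Lemma~\ref{lem:clock}]
Record the run of the clock in its usual tableau, where the entry of the scanned cell includes the state. The entry at time $a+1$ in cell $b$ is a fixed function of the entries at time $a$ in cells $b-1,b,b+1$. For $b=0$ it is a function of the last two.

Besides $\prec$ and $\rel{Tick}$, we use binary relations $<$ and $\sim$, and a tableau entry $c(x,y)$ coded by several binary relations. Write $x\to x'$ if $x\prec x'$ and $x'$ is not a tick. The sentence $\Theta$ asserts the following.
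\begin{enumerate}
\item The relation $<$ is irreflexive and transitive, and $x\prec y$ implies $x<y$.
\item If $x$ is a tick, then $c(x,y)$ is the initial entry of cell $0$ when $y$ is a tick, and is blank otherwise.
\item Let $x\to x'$ and $y\to y^+$. If $y$ is a tick, then $c(x',y)$ follows from $c(x,y),c(x,y^+)$ by the rule for cell $0$. If $y^-\to y$, then it follows from $c(x,y^-),c(x,y),c(x,y^+)$ by the general rule.
\item If $x\prec u$, and $u$ and $z$ are ticks, then $c(x,z)$ shows a ringing state.
\item Any two ticks satisfy $\sim$. If $x\sim y$, $x\to x'$ and $y\to y'$, then $x'\sim y'$.
\item If $x<y$, $x\prec u$ and $y\prec v$, where $u$ and $v$ are ticks, then $x\not\sim y$.
\end{enumerate}

(i) By axiom 1, a path has distinct elements. Between consecutive ticks it has a segment $x_0\to x_1\to\dots\to x_j$, where $x_0$ is a tick, $x_j$ is followed by a tick, and $j<n$. By axioms 2 and 3 and induction on $a$, the entry $c(x_a,x_b)$ is the true tableau entry whenever $a+b\le j$. By axiom 4, the clock rings at time $j$. By axioms 1, 5 and 6, different segments have different values of $j$. So there are at most $N(n)$ segments.

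(ii) For each time $j\le t$ at which the clock rings, take a segment of $j+1$ elements beginning with a tick. Concatenate these segments and append a final tick. Let $\mathrm{pos}(x)$ be the distance of $x$ from the latest tick at or before it. Let $<$ be the natural order, and let $\sim$ be equality of positions. Let $c(x,y)$ be the tableau entry at time $\mathrm{pos}(x)$ in cell $\mathrm{pos}(y)$. All six axioms hold, and $\ell\le(t+1)^2$.
\end{proof}

\section{Polynomial removal for subdivided cliques}\label{app:removal}

For $A_1,A_2,A_3\subseteq V$, write $A_1*A_2*A_3(z)=\Pr_{x,y}[x\in A_1,\ y\in A_2,\ z+x+y\in A_3]$, and define twofold convolutions in the same way. The main point is that, after deleting few elements from a set, every sum of three of the remaining elements has many representations.

\begin{lem}\label{lem:clean}
For $\eps\le1/2$, every $A\subseteq V$ has a subset $A^\circ$ with $|A\setminus A^\circ|\le\eps|V|/2$ such that $A*A*A(a_1+a_2+a_3)\ge\eps^{O(1)}$ for all $a_1,a_2,a_3\in A^\circ$.
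\end{lem}

We use polynomials $\F_2^n\to\F_2$. One of degree less than $n$ sums to zero, so its support has even size. The number of multilinear monomials of degree above $0.6n$ is at most $b_n=e^{-0.02n}2^n$, by Hoeffding's inequality.

\begin{claim}\label{clm:poly}
Let $X\subseteq\F_2^n$, and let $\mathcal J$ be the space of polynomials of degree at most $0.6n$ supported on $X$.
\begin{enumerate}
\item[(i)] At most $b_n$ points of $X$ are common zeros of $\mathcal J$.
\item[(ii)] If $|X|>2b_n$, then some polynomial $G$ of degree at most $0.2n$ is supported on $X+X$ and has $G(0)=1$.
\end{enumerate}
\end{claim}
\begin{proof}
The space $\mathcal J$ has codimension at most $b_n$ in $\F_2^X$, which gives (i). In (ii) its dimension exceeds $|X|/2$, so there are $F_1,F_2\in\mathcal J$ with $\sum_vF_1(v)F_2(v)=1$. Put $G(u)=\sum_vF_1(v)F_2(u+v)$. The summand has degree at most $1.2n$ in $(u,v)$. Summing over $v$ kills every monomial that misses one of the $n$ variables of $v$. So $G$ has degree at most $0.2n$.
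\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Let $\omega:\F_2^n\to V$ be a uniformly random linear map. A \emph{witness} for $a\in A$ is a polynomial $G$ of degree at most $0.6n$, with $G(0)=1$, such that $a+\omega(u)\in A$ throughout the support of $G$. Call $a$ \emph{$n$-thick} if it has a witness with probability at least $0.9$.

For fixed $\omega$ and $y\in V$, apply Claim~\ref{clm:poly}(i) to $\{u:y+\omega(u)\in A\}$. After translating the polynomials, we see that at most $b_n$ values of $u$ give a point $y+\omega(u)\in A$ with no witness. Now average over $y$ and $\omega$, and use Markov's inequality. The points of $A$ that are not $n$-thick have density at most $10e^{-0.02n}$.

Choose $m=O(\log(1/\eps))$ with $m\ge2$ and $20e^{-0.02m}\le\eps/2$, and put $n=150m$. Let $A^\circ$ consist of the points that are both $m$-thick and $n$-thick. For $a_1,a_2,a_3\in A^\circ$, put $A_i=A+a_i$. We show that $A_1*A_2*A_3(0)\ge8^{-n}$, which proves the lemma.

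First work in dimension $m$. With probability at least $0.7$, all three points have witnesses $G_i$. The polynomial $G_1(u)G_2(v)G_3(u+v)$ has degree less than $2m$ and equals $1$ at the origin. So it equals $1$ at another point. Hence, for some fixed $(u,v)\ne(0,0)$,
\[
\Pr_\omega[\omega(u)\in A_1,\ \omega(v)\in A_2,\ \omega(u+v)\in A_3]\ge0.7\cdot4^{-m}\ge2^{-3m}.
\]
If $u$ and $v$ are linearly independent, we are done. Otherwise two of $u,v,u+v$ are equal and nonzero. So two of the sets, say $A_2$ and $A_3$, have an intersection $D$ of density $w\ge2^{-3m}=2^{-n/50}$.

Now work in dimension $n\ge300$, and suppose that $A_1*A_2*A_3(0)<8^{-n}$. For uniformly random $y\in V$, let $X=\{u:y+\omega(u)\in D\}$. Call distinct $u,u'\in X$ a \emph{bad pair} if $\omega(u+u')\in A_1$. The expected number of bad pairs is at most $4^n\cdot A_1*D*D(0)<2^{-n}$. So with probability at least $0.9$ over $\omega$, a bad pair exists with probability at most $10\cdot2^{-n}<w/2$ over $y$.

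For every $\omega$, the expected size of $X$ is $w2^n$. So $|X|\ge w2^{n-1}>2b_n$ with probability at least $w/2$ over $y$. We can therefore fix $\omega$ and $y$ such that $a_1$ has a witness $G_1$, the set $X$ has no bad pair, and $|X|>2b_n$.

Take $G$ from Claim~\ref{clm:poly}(ii). The product $GG_1$ has degree at most $0.8n$ and equals $1$ at $0$. So it equals $1$ at some $d\ne0$. Then $d\in X+X$ and $\omega(d)\in A_1$, which gives a bad pair. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:removal}]
If $A$ is $\eps$-far from $\Gamma$-free, then $A^\circ$ contains a copy. Let $x_1,\dots,x_r$ be its branch vertices, and put $z_{ij}=x_i+x_j$. By Lemma~\ref{lem:clean}, $A*A*A(z_{ij})\ge\gamma$ for some $\gamma=\eps^{O(1)}$.

For $y\in V$ let $D_{ij,y}=A\cap(A+z_{ij}+y)$, and define
\[
\kappa_{ij}(d)=\E_y\big[A(y)\,(D_{ij,y}*D_{ij,y})(d)\big].
\]
Dropping two of the membership conditions shows that $0\le\kappa_{ij}(d)\le A*A*A(z_{ij}+d)$. All Fourier coefficients of $\kappa_{ij}$ are nonnegative. By Cauchy--Schwarz, its mean is at least $(A*A*A(z_{ij}))^2\ge\gamma^2$.

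Writing the images of the branch vertices as $x_i+d_i$, the $\Gamma$-density of $A$ is
\[
\E_{d_1,\dots,d_r}\prod_{i<j}A*A*A(z_{ij}+d_i+d_j)\ \ge\ \E_{d_1,\dots,d_r}\prod_{i<j}\kappa_{ij}(d_i+d_j)\ \ge\ \gamma^{r(r-1)}.
\]
For the last step, expand in characters. Every term is nonnegative, and we keep only the term in which all characters are trivial.
\end{proof}

\end{document}
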